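\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Sharp geometric Sobolev inequalities and semi-stable solutions]
{Sharp geometric-type Sobolev inequalities and the optimal integrability of semi-stable solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We sharpen the two main results of a paper of Cabr\'e and Sanch\'on. Their Sobolev inequality weights $|\nabla v|^p$ with the power $pr$ of the mean curvature of the level sets of $v$. We show that, for $r>0$, it holds exactly when $r\geq 1/p$, and we find its best constant and those of its Morrey and Trudinger counterparts. We then replace their $L^{2n/(n-4)}$ bound for the extremal solution of $-\Delta u=\lambda f(u)$ in a convex domain by the optimal one: if $n\geq11$, this solution lies in weak $L^{q_0}$, where $q_0=2n/(n-2\sqrt{n-1}-4)$. The underlying interior estimate holds for every nonlinearity. For nonnegative nonlinearities and $n\geq 23$ we also obtain the optimal weak-type bound for the gradient.
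\end{abstract}

\maketitle

\section{Introduction}

This paper deals with two problems that come from the work of Cabr\'e and Sanch\'on \cite{CS}. The first one concerns the functional
$$
I_{p,r}(v):=\left(\int_{\Omega\cap\{\nabla v\neq0\}}|H_v|^{pr}|\nabla v|^p\,dx\right)^{1/p},
\qquad H_v:=\frac{-1}{n-1}\dv\frac{\nabla v}{|\nabla v|}.
$$
Here $\Omega\subset\R^n$ is a smooth bounded domain, $n\geq2$, $p\geq1$, and $v\in C_0^\infty(\overline\Omega)$, that is, $v$ is smooth in $\overline\Omega$ and vanishes on $\partial\Omega$. For $r\geq1$ they proved
\begin{equation}\label{CSineq}
\|v\|_{L^{p_r^\star}(\Omega)}\leq C\,I_{p,r}(v)\quad\text{if }n>p(1+r),
\qquad\frac1{p_r^\star}:=\frac1p-\frac{1+r}n,
\end{equation}
together with inequalities of Morrey and Trudinger type. They asked what happens for $0<r<1$, and gave counterexamples for $0<r<2/p-1$. We show that the exact threshold is $r=1/p$, and that from this value on the best constants are those of radial functions.

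The second problem concerns solutions $u\in C^2(\Omega)$ of
\begin{equation}\label{eq}
-\Delta u=g(u)\quad\text{in }\Omega,\qquad g\in C^1(\R),
\end{equation}
which are \emph{semi-stable}, meaning that
\begin{equation}\label{stab}
\int_\Omega\big(|\nabla\xi|^2-g'(u)\xi^2\big)\,dx\geq0
\end{equation}
for all Lipschitz functions $\xi$ with compact support in $\Omega$. In \cite{CS}, inequality \eqref{CSineq} leads to an $L^{2n/(n-4)}$ estimate in convex domains. Interior $L^\infty$ estimates are now known for $n\leq9$, and BMO estimates for $n=10$ \cite{CFRS,PZZ,HZZ}. For $n\geq11$, the radial case \cite{CC} indicates that the critical exponents for $u$ and $\nabla u$ should be
$$
q_0:=\frac{2n}{n-2\sqrt{n-1}-4}\qquad\text{and}\qquad q_1:=\frac{2n}{n-2\sqrt{n-1}-2}.
$$
We prove, with no symmetry assumption, the endpoint bound $u\in L^{q_0,\infty}$ for all $n\geq11$, and the endpoint bound $\nabla u\in L^{q_1,\infty}$ when $g\geq0$ and $n\geq23$. As usual, $\|u\|_{L^{q,\infty}}=\sup_{\lambda>0}\lambda|\{|u|>\lambda\}|^{1/q}$. Unlike in \cite{CS}, these bounds are not deduced from \eqref{CSineq}, and the two parts of the paper are independent.

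\section{Main results}

\subsection{Geometric-type Sobolev inequalities}

Write $\omega=|\partial B_1|$ and $p'=p/(p-1)$. We associate to $\Omega$ and $r$ the radius $R$ given by
\begin{equation}\label{defR}
|B_R|=|\Omega|\ \text{ if }1\leq r\leq n-1,\qquad |\partial B_R|=|\partial\Omega|\ \text{ otherwise}.
\end{equation}

\begin{theorem}\label{thm:Sob}
Let $n\geq2$, $p\geq1$, and $r>0$. If $r\geq1/p$, every nonzero $v\in C_0^\infty(\overline\Omega)$ satisfies the following inequalities.
\begin{enumerate}
\item[$(a)$] If $n<p(1+r)$, or if $p=1$ and $n=1+r$, then
$$
\|v\|_{L^\infty(\Omega)}\leq C_1R^{1+r-\frac np}I_{p,r}(v),\qquad
C_1=\omega^{-\frac1p}\Big(\frac{p-1}{p(1+r)-n}\Big)^{1-\frac1p},
$$
where $C_1=1/\omega$ for $p=1$.
\item[$(b)$] If $n>p(1+r)$, then $\|v\|_{L^{p_r^\star}(\Omega)}\leq C_2I_{p,r}(v)$. Here $C_2=|B_1|^{1/p_r^\star}/\omega$ for $p=1$, while for $p>1$
$$
C_2=\frac{\|w_0\|_{L^{p_r^\star}(\R^n)}}{\||x|^{-r}\nabla w_0\|_{L^p(\R^n)}},\qquad
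w_0(x)=\big(1+|x|^{(1+r)p'}\big)^{1-\frac n{p(1+r)}}.
$$
\item[$(c)$] If $p>1$ and $n=p(1+r)$, then
$$
\int_\Omega\exp\Big\{C_3\Big(\frac{|v|}{I_{p,r}(v)}\Big)^{p'}\Big\}\,dx\leq C(p)|B_R|,\qquad C_3=n\,\omega^{\frac1{p-1}}.
$$
\end{enumerate}
The constants $C_1$, $C_2$, $C_3$ are optimal when $\Omega$ is a ball.

If instead $0<r<1/p$, then $\inf_{v\neq0}I_{p,r}(v)/\|v\|_{L^1(\Omega)}=0$. Hence none of the three inequalities holds, whatever the constants.
\end{theorem}

\begin{remark}[{\it The range of $r$}\rm]
For $r>0$, Theorem~2.1 of \cite{CS} covers $1\leq r\leq n-1$. In that range Theorem~\ref{thm:Sob} gives the same inequalities with their best constants. Together with the classical case $r=0$, it shows that \eqref{CSineq} holds if and only if $r\in\{0\}\cup[1/p,\infty)$. In the new ranges of $r$, parts $(a)$ and $(c)$ measure $\Omega$ by its perimeter instead of its volume.
\end{remark}

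\begin{remark}[{\it Earlier work}\rm]
The case $r=1/p$ with sharp constants goes back to the quermassintegral symmetrization of Tso \cite{Tso} and Trudinger \cite{Tr}. That method needs the perimeter of the level sets to be monotone, as well as the sharp Minkowski inequality for them. It was therefore limited to special classes of mean convex functions; see \cite[Section~2.1]{CS}. Castorina and Sanch\'on \cite{CaS} proved a symmetrization inequality, up to a multiplicative constant, for a larger functional.

We make no assumption on the level sets. We replace them by their outward minimizing hulls, in the spirit of \cite{Kl,HI}, and observe that the perimeter of the hull varies only through the set where it touches the level set. The sharp constants then come from the Minkowski inequality of Agostiniani, Fogagnolo, and Mazzieri \cite{AFM}.
\end{remark}

\subsection{Regularity of semi-stable and extremal solutions}

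Let $f\in C^1([0,\infty))$ be positive and increasing, with $f(t)/t\to\infty$ as $t\to\infty$, and consider
\begin{equation}\label{Gelfand}
-\Delta u=\lambda f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega.
\end{equation}
For $\lambda$ in a maximal interval $(0,\lambda^\star)$ this problem has a minimal positive classical solution $u_\lambda$, which is semi-stable. As $\lambda\uparrow\lambda^\star$, these functions increase to the \emph{extremal solution} $u^\star\in L^1(\Omega)$; see \cite{Du}. The next result has the hypotheses of \cite[Theorem~2.7]{CS}, in the dimensions where the optimal exponent is finite.

\begin{theorem}\label{thm:ext}
Let $n\geq11$, let $\Omega$ be convex, and let $f$ be as above. Then
$$
u^\star\in L^{q_0,\infty}(\Omega).
$$
Moreover, $\nabla u^\star\in L^{q_1,\infty}(\Omega)$ if $n\geq23$, and $\nabla u^\star\in L^4(\Omega)$ if $11\leq n\leq22$. If $\Omega$ is not convex, the same conclusions hold on its compact subsets.
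\end{theorem}

It follows from an interior estimate, in which $(u)_A$ denotes the average of $u$ over~$A$.

\begin{theorem}\label{thm:int}
Let $n\geq11$, let $g$ be any $C^1$ function, and let $u\in C^2(B_1)$ be a semi-stable solution of \eqref{eq} in $B_1$. Then
\begin{equation}\label{main-u}
\|u-(u)_{B_{1/2}}\|_{L^{q_0,\infty}(B_{1/2})}\leq C(n)\|\nabla u\|_{L^2(B_1)}.
\end{equation}
If in addition $g\geq0$, then
\begin{align}
\|\nabla u\|_{L^{q_1,\infty}(B_{1/2})}&\leq C(n)\|\nabla u\|_{L^2(B_1)}&&\text{if }n\geq23,\label{main-grad}\\
\|\nabla u\|_{L^{4}(B_{1/2})}&\leq C(n)\|\nabla u\|_{L^2(B_1)}&&\text{if }11\leq n\leq22.\label{main-4}
\end{align}
\end{theorem}

\begin{remark}[{\it Optimality}\rm]
Let $d=n-2\sqrt{n-1}-4$. The function $|x|^{-d/2}-1$ is the extremal solution in $B_1$ for $f(t)=(1+t)^{1+4/d}$; see \cite{BV}. It belongs to no Lorentz space strictly smaller than $L^{q_0,\infty}$, and its gradient belongs to none strictly smaller than $L^{q_1,\infty}$. In particular $u^\star\in L^{q_0}$ is false in general. Without a sign condition on $g$, the $L^2$ norm of $\nabla u$ controls no higher norm of $\nabla u$ \cite[Theorem~1.3]{HZZ}.
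\end{remark}

\begin{remark}[{\it Earlier work}\rm]
For radial solutions, the estimates below the exponents $q_0$ and $q_1$ are due to Cabr\'e and Capella \cite{CC}, and sharp pointwise bounds to Villegas \cite{Vi}. In the nonradial case, Cabr\'e, Figalli, Ros-Oton, and Serra \cite{CFRS} and Peng, Zhang, and Zhou \cite{PZZ} found the optimal Morrey estimates for $g\geq0$. Huang, Zhou, and Zou \cite{HZZ} extended them to all $g$. The Lebesgue exponents given by these estimates, like that of \cite{CS}, are $2+O(1/n)$, whereas $q_0=2+4/\sqrt n+O(1/n)$.

Interior $L^q$ estimates for all $q<q_0$, a question from \cite{CFRS}, are announced as forthcoming in \cite[remark after Theorem~1.4]{HZZ}. We have not seen that proof. Estimate \eqref{main-u} contains this range and reaches its endpoint. For the gradient, the best previous exponent that we know for $g\geq0$ is $2+4/(d+2)$ \cite[Theorem~1.1]{HZZ}, which is smaller than both $q_1$ and $4$.
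\end{remark}

\begin{remark}[{\it What remains open}\rm]
We have $q_1<4$ exactly when $n\geq23$. For $11\leq n\leq22$, estimate \eqref{main-4} falls short of the radial exponent, and we do not know whether \eqref{main-grad} holds. We also do not treat the boundary of nonconvex domains.
\end{remark}

The estimates of \cite{CC,CFRS} use a test function with one pole, and control the energy in one ball. A Lebesgue bound requires controlling it in many balls at once, with a constant that grows more slowly than their number. To achieve this we combine the test function $(x-y)\cdot\nabla u$ of \cite{CC,CFRS} with the function $|\nabla u|$ of Sternberg and Zumbrun \cite{SZ}, and we take an $L^\kappa$ norm with respect to the pole $y$, for a suitable $\kappa>2$.

\subsection{Plan of the paper}

Section~\ref{sec:Sob} contains a symmetrization result and the proof of Theorem~\ref{thm:Sob}. In Section~\ref{sec:stable} we construct the test function, derive energy bounds on families of cubes, and prove Theorems~\ref{thm:int} and~\ref{thm:ext}.

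\section{Geometric-type Sobolev inequalities. Proof of Theorem~\ref{thm:Sob}}\label{sec:Sob}

For a nonempty bounded open set $U$, define $\cR(U)$ by letting $\omega\cR(U)^{n-1}$ be the infimum of the perimeters of the bounded sets containing $U$. Then $\cR$ is monotone under inclusion, and $|U|\leq|B_{\cR(U)}|$ by the isoperimetric inequality. We write $H$ for the average of the principal curvatures. When $U$ is smooth we use two known facts.

First, the infimum is attained by a bounded open set $F\supset U$, the hull of $U$ \cite[Theorem~1.1]{FM}. Its boundary is $C^{1,1}$ outside a compact set $\Sigma$, with $\Sigma\cap\overline U=\emptyset$ and $\mathcal H^{n-2}(\Sigma)=0$. It is smooth and minimal outside $\overline U\cup\Sigma$. Almost everywhere on the contact set $\Gamma:=\partial F\cap\partial U$, its mean curvature is nonnegative and equals that of $\partial U$. See \cite{SWZ} and \cite[Theorem~1.3]{HI}.

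Second, we have
\begin{equation}\label{Mink}
\int_{\partial U}|H|\,d\sigma\geq\omega\,\cR(U)^{n-2}.
\end{equation}
This is \cite[Theorem~1.1]{AFM} for $n\geq3$. For $n=2$ it says that a closed curve has total curvature at least $2\pi$.

We need \eqref{Mink} with the integral restricted to $\Gamma$. For $n\leq7$ this is noted in \cite{AFM}; in general the singular set has to be removed.

\begin{lemma}\label{lem:contact}
If $U$ is smooth and $\beta\geq1$, then $\int_\Gamma H^\beta\,d\sigma\geq\omega\,\cR(U)^{n-1-\beta}$.
\end{lemma}

\begin{proof}
Since $|\Gamma|\leq\omega\cR(U)^{n-1}$, by H\"older's inequality it is enough to treat $\beta=1$. By \eqref{Mink} and the monotonicity of $\cR$, it suffices to find, for each $\eta>0$, a smooth bounded set $U'\supset U$ with $\int_{\partial U'}|H|\leq\int_\Gamma H+C\eta$.

Cover $\Sigma$ by finitely many balls $B_{\rho_i}(x_i)$, whose closed doubles do not meet $\overline U$, with $\sum\rho_i^{n-2}<\eta$. Let $\chi$ be the sum of standard cut-off functions equal to $1$ in $B_{\rho_i}(x_i)$ and supported in $B_{2\rho_i}(x_i)$. Comparing $F$ with its union with a ball gives $|\partial F\cap B_{2\rho_i}(x_i)|\leq C\rho_i^{n-1}$. Hence
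$$
\int_{\R^n}|D^2\chi|\,dx+\int_{\partial F}|\nabla\chi|\,d\sigma\leq C\eta.
$$
By Sard's theorem and the coarea formula, there is $\lambda\in(0,1)$ such that $\{\chi=\lambda\}$ is smooth, meets $\partial F$ transversally along a set $Z$, and satisfies
$$
\int_{\{\chi=\lambda\}}|H|\,d\sigma+\mathcal H^{n-2}(Z)\leq C\eta.
$$

The boundary of $F\cup\{\chi>\lambda\}$ avoids $\Sigma$, and it is $C^{1,1}$ except for a reentrant edge along $Z$. Fill in this edge using arcs of a small radius $\tau$ in the planes normal to $Z$. Each arc turns by less than $\pi$ and the remaining curvatures stay bounded, so this adds at most $\pi\mathcal H^{n-2}(Z)+O(\tau)$ to $\int|H|$. We obtain a $C^{1,1}$ set containing $U$ with $\int|H|\leq\int_\Gamma H+C\eta$. A nearby outer level set of a mollification of its signed distance function bounds the required $U'$. If $\Sigma=\emptyset$, only this last step is needed.
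\end{proof}

\begin{proposition}\label{prop:sym}
Let $p\geq1$, $r\geq1/p$, and $v\in C_0^\infty(\overline\Omega)$, and let $R$ be given by \eqref{defR}. There is a nonincreasing, absolutely continuous function $w$ on $[0,R]$ with $w(R)=0$, such that $|\{|v|>t\}|\leq|\{x\in B_R:w(|x|)>t\}|$ for all $t>0$, and
\begin{equation}\label{PS}
\omega\int_0^R\varrho^{\,n-1-pr}|w'(\varrho)|^p\,d\varrho\leq I_{p,r}(v)^p.
\end{equation}
\end{proposition}

\begin{proof}
Let $T=\max|v|$ and $U_t=\{|v|>t\}$. For a regular value $t\in(0,T)$ of $|v|$, let $F_t$ and $\Gamma_t$ be the hull and the contact set of $U_t$, and put
$$
e(t)=\int_{\partial U_t}|H_v|^{pr}|\nabla v|^{p-1}\,d\sigma.
$$
By the coarea formula, $\int_0^Te\,dt=I_{p,r}(v)^p$. We claim that there is a nonincreasing function $\rho:(0,T)\to(0,R]$ with $|U_t|\leq|B_{\rho(t)}|$ and
\begin{equation}\label{claim}
\rho'(t)<0,\qquad\omega\rho(t)^{n-1-pr}|\rho'(t)|^{1-p}\leq e(t)\qquad\text{for a.e. }t.
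\end{equation}

If $1\leq r\leq n-1$, define $\rho$ by $|B_{\rho(t)}|=|U_t|$. At regular values we have $-\omega\rho^{n-1}\rho'=\int_{\partial U_t}|\nabla v|^{-1}d\sigma$. Since $\rho\leq\cR(U_t)$, Lemma~\ref{lem:contact} and H\"older's inequality give
$$
\omega\rho^{n-1-r}\leq\int_{\Gamma_t}H^r\,d\sigma\leq e^{1/p}\big(\omega\rho^{n-1}|\rho'|\big)^{1-1/p},
$$
which is \eqref{claim}.

For the other values of $r$, let $\rho(t)=\cR(U_t)\leq\cR(\Omega)\leq R$. Fix a regular value $t$ at which $\rho$ is differentiable. Let $\Phi_\tau$ be the flow of a smooth vector field which equals $\nabla|v|/|\nabla v|^2$ near $\partial U_t$ and is supported in a small neighborhood of $\partial U_t$. For $|\tau|$ small we have $\Phi_\tau(U_t)=U_{t+\tau}$. Thus $\omega\rho(t+\tau)^{n-1}$ is at most the perimeter of $\Phi_\tau(F_t)$, with equality at $\tau=0$, and so the two derivatives at $\tau=0$ agree. As $\partial F_t$ is minimal away from $\Gamma_t$, the first variation formula gives
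$$
-\omega\rho^{n-2}\rho'=\int_{\Gamma_t}\frac H{|\nabla v|}\,d\sigma>0.
$$
Now $\beta:=r+1-1/p\geq1$, precisely because $r\geq1/p$. By Lemma~\ref{lem:contact} and H\"older's inequality,
$$
\omega\rho^{n-1-\beta}\leq\int_{\Gamma_t}\big(H^{pr}|\nabla v|^{p-1}\big)^{\frac1p}\Big(\frac H{|\nabla v|}\Big)^{1-\frac1p}d\sigma
\leq e^{1/p}\big(\omega\rho^{n-2}|\rho'|\big)^{1-1/p}.
$$
This is again \eqref{claim}.

Set $w(\varrho)=|\{t\in(0,T):\rho(t)>\varrho\}|$. The measure $-dw$ is the image of Lebesgue measure under $\rho$. Since $\rho$ is monotone and $\rho'\neq0$ a.e., this measure is absolutely continuous and $|w'(\rho(t))|=1/|\rho'(t)|$ for a.e. $t$. The left hand side of \eqref{PS} therefore equals $\omega\int_0^T\rho^{n-1-pr}|\rho'|^{1-p}dt$, and \eqref{PS} follows from \eqref{claim}. Finally, $\{w(|x|)>t\}$ is the ball of radius $\rho(t^+)$, and its volume is at least $\lim_{t'\downarrow t}|U_{t'}|=|U_t|$.
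\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:Sob}}]
Let $r\geq1/p$, and let $w$ be given by Proposition~\ref{prop:sym}.

$(a)$ We have $\|v\|_{L^\infty}\leq\int_0^R|w'|\,d\varrho$. Apply H\"older's inequality with the weight $\varrho^{\,n-1-pr}$ and use \eqref{PS}.

$(b)$ Put $m=n/(1+r)>p$ and $\zeta=\varrho^{1+r}$. Then $p_r^\star=mp/(m-p)$, and
$$
\varrho^{\,n-1}d\varrho=\frac{\zeta^{m-1}d\zeta}{1+r},\qquad
\varrho^{-r}\frac{dw}{d\varrho}=(1+r)\frac{dw}{d\zeta}.
$$
For $p>1$, Bliss' inequality \cite{Bl} (see also \cite[Lemma~2]{Ta}) states that the quotient $\|w\|_{L^{mp/(m-p)}}/\|dw/d\zeta\|_{L^p}$, with norms taken in the measure $\zeta^{m-1}d\zeta$, is maximized by $(1+\zeta^{p'})^{1-m/p}$ among functions vanishing at infinity. This gives $(b)$. For $p=1$, Minkowski's integral inequality bounds the $L^{p_r^\star}$ norm of $w(|x|)$ by $|B_1|^{1/p_r^\star}\int_0^R\varrho^{\,n-1-r}|w'|\,d\varrho$.

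$(c)$ Put $\tau=n\log(R/\varrho)$ and $\varphi(\tau)=C_3^{1/p'}w(\varrho)/I_{p,r}(v)$. Then $\varphi(0)=0$, and \eqref{PS} reads $\int_0^\infty|\varphi'|^p\,d\tau\leq1$. Since $|\Omega|\leq|B_R|$, the integral in $(c)$ is at most $|B_R|\int_0^\infty\exp(\varphi^{p'}-\tau)\,d\tau$. By Moser's lemma \cite{Mo} (see \cite[Lemma~1]{Ad} for all $p>1$), this last integral is bounded by a constant $C(p)$.

For radial $v$ we have $|H_v|=1/|x|$, so that $I_{p,r}(v)^p$ is the integral in \eqref{PS} for the profile of $v$. The three one-dimensional inequalities just used are sharp, also among smooth profiles which are constant near the origin. Hence $C_1$, $C_2$, $C_3$ are optimal in a ball.

Finally, let $0<r<1/p$. After a translation and a dilation, $K:=[-1,1]^n\subset\Omega$. Take a smooth function $\psi$ equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. For even $m$, let $v_m(x)=\psi(\|x\|_m)$, where $\|\cdot\|_m$ is the $\ell^m$ norm. Since $n^{-1/2}\leq|\nabla\|x\|_m|\leq1$, we have
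$$
I_{p,r}(v_m)^p\leq C\int_K\big|D^2\|x\|_m\big|^{pr}dx.
$$
These Hessians are bounded in $L^1(K)$, by convexity. As $m\to\infty$, they tend to zero at every point where $\max_i|x_i|$ is attained by a single index. Since $pr<1$, Egorov's theorem and H\"older's inequality give $I_{p,r}(v_m)\to0$. On the other hand, all the functions $v_m$ equal $1$ in $B_{1/4}$.
\end{proof}

\section{Semi-stable solutions. Proof of Theorems~\ref{thm:int} and~\ref{thm:ext}}\label{sec:stable}

In this section $n\geq11$, and constants depend only on $n$ unless otherwise stated. We put
$$
h=\sqrt{n-1},\qquad a=2(h+1),\qquad d=n-2-a=(h+1)(h-3)>0.
$$
Note that $h^2=a+d+1$ and $a^2/4-2a=d$.

Multiplying $u$ by a positive constant preserves the hypotheses of Theorem~\ref{thm:int}, with a new $g$. By scaling, covering, and Poincar\'e's inequality, we may thus assume that $u$ is a semi-stable solution in $B_{5n}$ with
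$$
\int_{B_{5n}}|\nabla u|^2\,dx=1,
$$
and prove the estimates in the cube $Q_0=[0,1)^n$. Dyadic cubes will have side at most $1$, and $3Q$, $5Q$ denote the concentric dilates of a cube $Q$.

Let $L=\Delta+g'(u)$. By elliptic regularity $u\in W^{3,q}_{\rm loc}$ for all $q<\infty$, and $L\partial_iu=0$ a.e. Where $\nabla u\neq0$ we write
$$
\nu=\frac{\nabla u}{|\nabla u|},\qquad N=D\nu,\qquad\cA=|\nabla u||N|,\qquad X_T=X-(X\cdot\nu)\nu,
$$
and we set $\cA=0$ elsewhere. The range of $N$ is orthogonal to $\nu$, and
\begin{equation}\label{frame}
(\nabla|\nabla u|)_T=|\nabla u|N\nu,\qquad\Delta u=\partial_\nu|\nabla u|+|\nabla u|\tr N,\qquad|\nabla u|\,L|\nabla u|=\cA^2.
\end{equation}
The last identity and \eqref{stab} give the inequality of Sternberg and Zumbrun (see \cite{SZ} and \cite[Lemma~2.3]{CFRS}): for Lipschitz $\eta$ with compact support,
\begin{equation}\label{SZ}
\int\cA^2\eta^2\,dx\leq\int|\nabla u|^2|\nabla\eta|^2\,dx.
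\end{equation}

\subsection{A test function with many poles}

Given a pole $y\neq x$, define
$$
z=\frac{x-y}{|x-y|^2},\qquad t=\frac{z\cdot\nu}{|z|},\qquad\widetilde NX=NX-(z\cdot\nu)X+(X\cdot\nu)z.
$$
All derivatives below are taken in $x$. The matrix $\widetilde N$ vanishes if $u$ is radial about $y$. Its range is orthogonal to $\nu$, it equals $N-(z\cdot\nu)\mathrm{Id}$ on $\nu^\perp$, and $\widetilde N\nu=N\nu+z_T$. Therefore
\begin{equation}\label{Ntilde}
|\widetilde N|^2=|N|^2-2(z\cdot\nu)\tr N+2z\cdot N\nu+(n-1)|z|^2-(n-2)|z_T|^2
\end{equation}
and
\begin{equation}\label{Nlower}
|\widetilde N|\geq|z-z_0|,\qquad\text{where }z_0:=\frac{\tr N}{n-1}\,\nu-N\nu\text{ does not depend on }y.
\end{equation}
Differentiating $t$ we find $\nabla t=\widetilde N^\top z/|z|=\widetilde N^\top z_T/|z|$, so that
\begin{equation}\label{gradt}
|\nabla t|^2\leq(1-t^2)|\widetilde N|^2.
\end{equation}

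\begin{lemma}\label{lem:one}
Let $0<\eps\leq1$, and set
$$
\delta=d-\eps a,\qquad G=\frac1{\eps+(1-\eps)t^2},\qquad\phi=\frac{|\nabla u|}{|x-y|^{h}\sqrt G}.
$$
Then $\phi L\phi=\dv(\phi^2j)+\phi^2M$ a.e. in $\{\nabla u\neq0\}$, where
\begin{align*}
j&=-(h+1)z+G(z-2z_T),\\
M&=\eps G|\widetilde N|^2+\eps(1-\eps)G^2|\nabla t|^2+\delta G|z_T|^2.
\end{align*}
\end{lemma}

\begin{proof}
Let $c=(x-y)\cdot\nabla u$, $\phi_2=|x-y|^{-h}|\nabla u|$, and $\phi_1=t\phi_2=|x-y|^{-a/2}c$. We use the product rule
$$
\eta\psi\,L(\eta\psi)=\eta^2\psi L\psi+\dv(\psi^2\eta\nabla\eta)-\psi^2|\nabla\eta|^2.
$$

We have $Lc=2\Delta u$ and
$$
2c\Delta u=\dv\big(2c\nabla u-|\nabla u|^2(x-y)\big)+(n-2)|\nabla u|^2.
$$
Taking $\psi=c$ and $\eta=|x-y|^{-a/2}$, we obtain
$$
\phi_1L\phi_1=\dv J_1+\phi_2^2|z|^2\Big(n-2+a(2t^2-1)-\frac{a^2}4t^2\Big)=\dv J_1+d\,\phi_2^2|z_T|^2,
$$
where $J_i:=-(h+1)\phi_i^2z+\phi_2^2(z-2z_T)$ for $i=1,2$.

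Taking $\psi=|\nabla u|$ and $\eta=|x-y|^{-h}$, we obtain
$$
\phi_2L\phi_2=\dv(-h\phi_2^2z)+\phi_2^2\big(|N|^2-(n-1)|z|^2\big).
$$
Moreover, $\phi_2^2z_T=|x-y|^{-a}\big(|\nabla u|^2(x-y)-c\nabla u\big)$, and \eqref{frame} gives
$$
\dv(\phi_2^2z_T)=\phi_2^2\big((n-1)|z|^2+z\cdot N\nu-(z\cdot\nu)\tr N-a|z_T|^2\big).
$$
Since $J_2=-h\phi_2^2z-2\phi_2^2z_T$, these two identities and \eqref{Ntilde} yield
$$
\phi_2L\phi_2=\dv J_2+\phi_2^2\big(|\widetilde N|^2+(d-a)|z_T|^2\big).
$$

Finally, $\phi^2=(1-\eps)\phi_1^2+\eps\phi_2^2$ and $\phi_2^2=G\phi^2$. By Lagrange's identity,
$$
\phi L\phi=(1-\eps)\phi_1L\phi_1+\eps\phi_2L\phi_2+\eps(1-\eps)\phi^{-2}|\phi_2\nabla\phi_1-\phi_1\nabla\phi_2|^2.
$$
As $\phi_2\nabla\phi_1-\phi_1\nabla\phi_2=\phi_2^2\nabla t$, the lemma follows.
\end{proof}

The next proposition is the main step. The strict inequality $s>n-4$ is what will give the endpoint exponent.

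\begin{proposition}\label{prop:key}
There is $s\in(n-4,n-3)$, depending only on $n$, with the following property. Let $E\subset5Q_0$ be a union of dyadic cubes of side $\ell$, let $w_E(x)=\int_E|x-y|^{-s}dy$, and let $\theta=2h/s\in(0,1)$. Then
\begin{equation}\label{key}
\int_E|\nabla u|^2\,dx\leq C\ell^{\,s+2-n}\,\|w_E\|_{L^\infty}^{1-\theta}\,|E|^\theta.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. An identity.} The parameters $s$ and $\eps$ are chosen in Step~2. Put $\kappa=s/h$ and $k=\kappa-2$, and note that $s=n-4$ corresponds to $k=d/h$. With $\phi$ as in Lemma~\ref{lem:one}, define
$$
\xi(x)=\Big(\int_E\phi^\kappa\,dy\Big)^{1/\kappa}.
$$
At a point $x$ with $\nabla u(x)\neq0$, denote by $\langle\cdot\rangle$ the average over $y\in E$ for the probability measure $(\phi/\xi)^\kappa dy$. Since $s+2<n$, we may differentiate twice under the integral sign. The vector $Y:=\nabla\log\phi-\nabla\log\xi$ satisfies $\langle Y\rangle=0$, and
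$$
\frac{L\xi}\xi=\Big\langle\frac{L\phi}\phi+(k+1)|Y|^2\Big\rangle,\qquad
\dv\big(\xi^2\langle j\rangle\big)=\xi^2\Big\langle\frac{\dv(\phi^2j)}{\phi^2}+kY\cdot j\Big\rangle.
$$
For the second formula, write $\xi^2\langle j\rangle=\int_E(\phi/\xi)^k\phi^2j\,dy$. By Lemma~\ref{lem:one},
\begin{equation}\label{xi-id}
\xi L\xi=\dv\big(\xi^2\langle j\rangle\big)+\xi^2\mathcal E,\qquad\mathcal E:=\big\langle M+(k+1)|Y|^2-kY\cdot j\big\rangle.
\end{equation}

Let $U=(1-\eps)Gt\nabla t$. Then $Y+hz-U$ does not depend on $y$. Since $\langle Y\rangle=0$, it follows that
$$
h\langle Y\cdot z\rangle=\langle Y\cdot U-|Y|^2\rangle,\qquad h\langle Y\cdot z_T\rangle=\langle Y\cdot U_T-|Y_T|^2\rangle.
$$
Writing $-j=hz+2z_T-(G-1)(z-2z_T)$, we arrive at
\begin{equation}\label{E}
\mathcal E=\Big\langle M+|Y|^2-\frac{2k}h|Y_T|^2+kY\cdot V\Big\rangle,
\end{equation}
where $V:=U+\frac2hU_T-(G-1)(z-2z_T)$.

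\smallskip
\emph{Step 2. Positivity.} We choose $s$ and $\eps$ so that, for some $c=c(n)>0$,
\begin{equation}\label{pos}
\mathcal E\geq c\,\langle|\widetilde N|^2\rangle.
\end{equation}

If $n\geq26$, then $d\geq a$. Take $\eps=1$ and $s=n-7/2$, so that $2kh=2d+1$. In this case $G=1$, $V=0$, and $Y=-h(z-\langle z\rangle)$. Hence $\langle|z_T|^2\rangle\geq h^{-2}\langle|Y_T|^2\rangle$, and
$$
\mathcal E\geq\langle|\widetilde N|^2\rangle+\frac{d-a+h^2-2kh}{h^2}\langle|Y_T|^2\rangle=\langle|\widetilde N|^2\rangle.
$$

If $11\leq n\leq25$, then $3<h<5$ and $\gamma:=a-d=(h+1)(5-h)\in(0,8)$. Take
$$
\eps=\frac d{a+\gamma/2}=\frac{2(h-3)}{9-h}\in(0,1),\qquad\text{so that}\quad\delta=\frac{\eps\gamma}2,\quad d(1-\eps)=\frac{3\eps\gamma}2.
$$
Let $S=1-t^2$, and note that $1/G=t^2+\eps S=1-(1-\eps)S$. Split $M=M_1+M_2$ with $M_2=\delta G|z_T|^2=\delta GS|z|^2$. By \eqref{gradt},
$$
SM_1\geq\eps G^2\big(G^{-1}+(1-\eps)S\big)|\nabla t|^2=\eps G^2|\nabla t|^2.
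$$
Consequently
$$
|U|^2\leq\frac{(1-\eps)^2t^2S}\eps M_1,\qquad(G-1)^2|z|^2=\frac{(1-\eps)^2GS}\delta M_2.
$$
Set $b=(1+2/h)^2$. Since $|z-2z_T|=|z|$, the Cauchy--Schwarz inequality gives
$$
|V|^2\leq\frac{(1-\eps)^2}{\eps\delta}\big(b\delta t^2S+\eps GS\big)M.
$$
Now $\eps GS=1-Gt^2$ and $G\geq4(1-1/G)=4(1-\eps)S$. As $t^2S\leq1/4$, we get
$$
b\delta t^2S+\eps GS\leq1+\big(b\delta-4(1-\eps)\big)t^2S\leq\Lambda:=\max\{1,\eps+b\delta/4\}.
$$
If $2k<h$, minimizing in $|Y|$ in \eqref{E} therefore leads to
\begin{equation}\label{frac}
\mathcal E\geq\Big(1-\frac{k^2(1-\eps)^2\Lambda}{4\eps\delta(1-2k/h)}\Big)\langle M\rangle.
\end{equation}

At $k=d/h$ we have $1-2k/h=(\gamma+1)/h^2>0$, and the fraction in \eqref{frac} equals $9\gamma\Lambda/(8(\gamma+1))$. We check that it is less than $1$, that is,
\begin{equation}\label{num}
\Lambda<\frac89\Big(1+\frac1\gamma\Big).
\end{equation}
The right hand side exceeds $1$ because $\gamma<8$. If $n\leq17$, then $h\leq4$, $\eps\leq2/5$, and
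$$
\frac{b\delta}4=\frac{(h+2)^2(h+1)}{h^2}\cdot\frac{(5-h)(h-3)}{4(9-h)}\leq\frac{45}4\cdot\frac1{20}=\frac9{16}.
$$
Here we used that the first factor is convex in $h$ and at most $45/4$ at $h=3$ and $h=4$. Thus $\Lambda=1$. The remaining eight dimensions are covered by the following values.
$$
\begin{array}{c|cccccccc}
n&18&19&20&21&22&23&24&25\\\hline
\eps+b\delta/4\ <&1.04&1.09&1.13&1.15&1.15&1.14&1.11&1.07\\
\frac89(1+1/\gamma)\ >&1.08&1.11&1.14&1.19&1.27&1.39&1.64&2.38
\end{array}
$$
This proves \eqref{num}. By continuity, the coefficient in \eqref{frac} remains positive for some $s$ slightly larger than $n-4$. Since $M\geq\eps|\widetilde N|^2$, we obtain \eqref{pos}.

\smallskip
\emph{Step 3. Use of semi-stability.} We can write $\xi^2=\Phi(x,\nabla u)$ and $\xi^2\langle j\rangle=\Psi(x,\nabla u)$, where $\Phi(x,P)$ and $\Psi(x,P)$ are homogeneous of degree two in $P$ and, for $P\neq0$, of class $C^2$ and $C^1$ respectively. Hence $\xi$ and $\xi^2\langle j\rangle$ are locally Lipschitz, and $\xi^2\in W^{2,2}_{\rm loc}$. On $\{\nabla u=0\}$ the functions $\xi$, $\nabla\xi^2$, and $\xi^2\langle j\rangle$ vanish, and so do their derivatives a.e. Thus \eqref{xi-id} holds a.e. in $B_{5n}$, if we read $\xi\Delta\xi$ as $\frac12\Delta\xi^2-|\nabla\xi|^2$ and set $\xi^2\mathcal E=0$ on $\{\nabla u=0\}$.

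Let $\zeta\in C_c^\infty(B_{5n})$ equal $1$ within distance $1$ of $5Q_0$. Using $\xi\zeta$ in \eqref{stab} and integrating by parts, we find
\begin{equation}\label{tested}
\int\zeta^2\xi^2\mathcal E\,dx\leq\int\xi^2\big(|\nabla\zeta|^2+\langle j\rangle\cdot\nabla\zeta^2\big)\,dx\leq C|E|^\theta.
\end{equation}
Indeed, on the support of $\nabla\zeta$ we have $|x-y|\geq1$, so that $|j|\leq C$ and $\xi^2\leq|E|^\theta|\nabla u|^2$.

Since $1\leq G\leq1/\eps$, the function $\phi^\kappa$ is comparable to $|\nabla u|^\kappa|x-y|^{-s}$. By \eqref{pos} and \eqref{Nlower},
$$
\xi^2\mathcal E\geq c\,|\nabla u|^2w_E^{\theta-1}\int_E|z-z_0|^2|x-y|^{-s}\,dy.
$$
If $x\in E$, then $E$ contains a cube of side $\ell/2$ with a vertex at $x$. By scaling, the last integral is then at least
$$
\ell^{\,n-s-2}\min_{X\in\R^n}\int_{(0,1/2)^n}\Big|\frac y{|y|^2}-X\Big|^2|y|^{-s}\,dy,
$$
and this minimum is positive. Together with \eqref{tested}, this gives \eqref{key}.
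\end{proof}

\subsection{Estimates on families of cubes}

From now on $s$ is the exponent of Proposition~\ref{prop:key}.

\begin{lemma}\label{lem:count}
There is $\vartheta\in\big(0,\frac{2h}{n-4}\big)$, depending only on $n$, such that every family $\mathcal F$ of $m$ dyadic subcubes of $Q_0$ of side $\ell$ satisfies
\begin{align}
\sum_{Q\in\mathcal F}\int_{3Q}|\nabla u|^2\,dx&\leq C\ell^{\,a}m^{1-(s-2h)/n},\label{count1}\\
\sum_{Q\in\mathcal F}\int_{3Q}\cA^2\,dx&\leq C\ell^{\,2h}m^{\vartheta}.\label{count2}
\end{align}
\end{lemma}

\begin{proof}
Fix $\alpha\in(s,n]$. Let $\mathcal G$ be a family of dyadic cubes of side $\rho$ in $3Q_0$, and assume that
\begin{equation}\label{sparse}
\text{each dyadic cube of side $\rho'\in[\rho,1]$ contains at most $(\rho'/\rho)^\alpha$ cubes of $\mathcal G$.}
\end{equation}
The set $E=\bigcup_{Q\in\mathcal G}3Q$ then satisfies $|E\cap B_{\rho'}(x)|\leq C\rho^n\min\{(\rho'/\rho)^\alpha,\#\mathcal G\}$ for all $x$ and all $\rho'\geq\rho$. Summing over dyadic annuli gives $w_E\leq C\rho^{n-s}(\#\mathcal G)^{1-s/\alpha}$, with $C$ depending also on $\alpha$. The cubes $3Q$ have bounded overlap and $s\theta=2h$. Hence \eqref{key} yields
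\begin{equation}\label{count0}
\sum_{Q\in\mathcal G}\int_{3Q}|\nabla u|^2\,dx\leq C\rho^{\,a}(\#\mathcal G)^{1-(s-2h)/\alpha}.
\end{equation}
For $\alpha=n$ condition \eqref{sparse} always holds, and we obtain \eqref{count1}.

Since $s>n-4$, we can choose $\alpha>s$ so close to $s$ that $\vartheta:=1-(s-2h)/\alpha$ is less than $2h/(n-4)$. Among all coverings of $\bigcup_{Q\in\mathcal F}3Q$ by dyadic cubes in $3Q_0$ with sides in $[\ell,1]$, take one which minimizes the sum of the $\alpha$-th powers of the sides. Let $\mathcal G_\rho$ be the family of its cubes of side $\rho$. By minimality, $\mathcal G_\rho$ satisfies \eqref{sparse} and $\#\mathcal G_\rho\leq3^nm(\ell/\rho)^\alpha$.

By \eqref{SZ}, we have $\int_Q\cA^2\leq C\rho^{-2}\int_{3Q}|\nabla u|^2$ for $Q\in\mathcal G_\rho$. Thus \eqref{count0} bounds the left hand side of \eqref{count2} by
$$
C\sum_{\rho\geq\ell}\rho^{2h}\big(m(\ell/\rho)^\alpha\big)^\vartheta=C\ell^{\,2h}m^\vartheta\sum_{\rho\geq\ell}(\rho/\ell)^{s-\alpha}\leq C\ell^{\,2h}m^\vartheta,
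$$
where the sums run over dyadic values of $\rho$.
\end{proof}

For an integrable function $F\geq0$ on $3Q_0$ and for $x\in Q_0$, define
$$
W_\ell[F](x)=\Big(\ell^{\,2-n}\int_{B_\ell(x)}F\Big)^{1/2},\qquad W[F]=\sum_{\ell=1,\frac12,\frac14,\dots}W_\ell[F].
$$
We estimate $W[F]$ by splitting the scales, as in Hedberg's argument \cite{He}.

\begin{lemma}\label{lem:weak}
Let $0<\beta<n-2$ and $0<\mu<(\beta+2)/n$. Assume that
$$
\sum_{Q\in\mathcal F}\int_{3Q}F\,dx\leq\ell^{\,\beta}(\#\mathcal F)^\mu
$$
for every $\ell$ and every family $\mathcal F$ of dyadic subcubes of $Q_0$ of side $\ell$. Then the norm of $W[F]$ in $L^{2n/(n-2-\beta),\infty}(Q_0)$ is at most $C(n,\beta,\mu)$.
\end{lemma}

\begin{proof}
Let $\tau=(n-2-\beta)/2$ and $q=2/(1-\mu)$. The condition on $\mu$ means that $q\tau<n$, so we can fix $\eta>0$ with $q(\tau+\eta)<n$. Families with one cube give $W_\ell[F]\leq\ell^{-\tau}$. If $m$ cubes of side $\ell$ meet $\{W_\ell[F]>\lambda\}$, then $m\lambda^2\ell^{\,n-2}\leq\ell^{\,\beta}m^\mu$. Therefore
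$$
|\{W_\ell[F]>\lambda\}|\leq\ell^{\,n}(\lambda\ell^{\,\tau})^{-q}\qquad\text{for all }\lambda>0.
$$
Given $\lambda>0$, let $\ell_0=\lambda^{-1/\tau}$. The scales $\ell\geq\ell_0$ contribute at most $C\lambda$ to $W[F]$. So do the scales $\ell<\ell_0$, except on the union of the sets $\{W_\ell[F]>\lambda(\ell/\ell_0)^\eta\}$. This union has measure at most
$$
\sum_{\ell<\ell_0}\ell^{\,n}(\ell/\ell_0)^{-q(\tau+\eta)}\leq C\ell_0^{\,n}=C\lambda^{-n/\tau}.\qedhere
$$
\end{proof}

\subsection{Proof of Theorem~\ref{thm:int}}

The sign of $g$ enters only through the following pointwise bound. Its proof combines a truncated form of an integration by parts from \cite[Section~2]{CFRS} with the iteration of Kilpel\"ainen and Mal\'y \cite{KM}.

\begin{lemma}\label{lem:point}
If $\Delta u\leq0$, then $|\nabla u(x)|\leq C+CW[\cA^2](x)$ for all $x\in Q_0$.
\end{lemma}

\begin{proof}
Write $v=|\nabla u|$, and let $\lambda>0$. The vector field $(v-\lambda)_+\nu$ is locally Lipschitz. By \eqref{frame}, its divergence in $\{v>\lambda\}$ is $\Delta u-\lambda\tr N$. In this set we have $\lambda|\tr N|\leq C\cA$ and $|\nabla v|\leq-\Delta u+C\cA$. Hence, for every cut-off function $\zeta\geq0$,
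\begin{equation}\label{DG}
\int|\nabla(v-\lambda)_+|\,\zeta\,dx\leq C\int\cA\,\zeta\,dx+C\int(v-\lambda)_+|\nabla\zeta|\,dx.
\end{equation}

Let $B^i=B_{2^{-i}}(x)$ and $\lambda_0=1$. For a constant $K>1$, define recursively
$$
\delta_i=\big((v-\lambda_i)_+\big)_{B^i},\qquad\lambda_{i+1}=\lambda_i+K\delta_i.
$$
By Chebyshev's inequality, $|\{v>\lambda_{i+1}\}\cap B^i|\leq|B^i|/K$. Take a cut-off function $\zeta$ between $B^{i+1}$ and $B^i$, and apply the inequalities of H\"older and Sobolev to $(v-\lambda_{i+1})_+\zeta$. Using \eqref{DG} we get
$$
\delta_{i+1}\leq CK^{-1/n}\big(\delta_i+2^{-i}(\cA)_{B^i}\big).
$$
Fix $K$ so that $CK^{-1/n}\leq1/2$. Then
$$
\sum_i\delta_i\leq2\delta_0+\sum_i2^{-i}(\cA)_{B^i}\leq C+CW[\cA^2](x).
$$
The right hand side is finite because $\cA$ is locally bounded. Thus $\delta_i\to0$, and the continuity of $v$ gives $v(x)\leq\lim\lambda_i=1+K\sum\delta_i$.
\end{proof}

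\begin{proof}[Proof of Theorem~{\rm\ref{thm:int}}]
Poincar\'e's inequality in the balls $B_\ell(x)$ gives
$$
|u(x)-(u)_{Q_0}|\leq C+CW[|\nabla u|^2](x)\qquad\text{for }x\in Q_0.
$$
Since $s>n-4$, we have $1-(s-2h)/n<(a+2)/n$. By \eqref{count1}, Lemma~\ref{lem:weak} applies to a multiple of $|\nabla u|^2$ with $\beta=a$. As $2n/(n-2-a)=q_0$, this proves \eqref{main-u}.

Assume now $g\geq0$. By Lemma~\ref{lem:point} it suffices to estimate $W[\cA^2]$. If $n\geq23$, then $n\geq4h+4$, and hence
$$
\vartheta<\frac{2h}{n-4}\leq\frac{2h+2}n.
$$
By \eqref{count2}, Lemma~\ref{lem:weak} applies with $\beta=2h$. As $2n/(n-2-2h)=q_1$, this proves \eqref{main-grad}.

If $11\leq n\leq22$, then $\sigma_0:=(n-4)/(4h)<1$. By \eqref{SZ}, the left hand side of \eqref{count2} is also bounded by a constant. It is therefore at most $C\ell^{\,2h\sigma}m^{\vartheta\sigma}$ for every $\sigma\in(0,1)$. For $\sigma=\sigma_0$ we have
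$$
\vartheta\sigma<\frac12=\frac{2h\sigma+2}n,\qquad\frac{2n}{n-2-2h\sigma}=4.
$$
Taking $\sigma$ slightly larger than $\sigma_0$, Lemma~\ref{lem:weak} bounds $W[\cA^2]$ in $L^{q,\infty}(Q_0)$ for some $q>4$. This implies \eqref{main-4}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ext}}

We use two known estimates. By \cite[Theorem~1.2]{CFRS}, a semi-stable solution in $B_1$ with $g\geq0$ satisfies
\begin{equation}\label{energy}
\|\nabla u\|_{L^2(B_{1/2})}\leq C(n)\|u\|_{L^1(B_1)}.
\end{equation}
If $\Omega$ is convex, the moving planes method \cite{GNN,FLN} (see also \cite[Proposition~4.3]{CS}) provides a neighborhood $\Omega'$ of $\partial\Omega$ in $\Omega$, depending only on $\Omega$, such that
\begin{equation}\label{bdry}
\|u_\lambda\|_{L^\infty(\Omega')}\leq C(\Omega)\|u_\lambda\|_{L^1(\Omega)}.
\end{equation}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:ext}}]
Extend $f$ to a positive $C^1$ function on $\R$. We have $0\leq u_\lambda\leq u^\star\in L^1(\Omega)$. By \eqref{energy} and Theorem~\ref{thm:int}, on each compact subset of $\Omega$ the functions $u_\lambda$ and $\nabla u_\lambda$ are bounded in the spaces of the statement, uniformly in $\lambda$.

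If $\Omega$ is convex, \eqref{bdry} bounds $u_\lambda$ and $\lambda f(u_\lambda)$ in $\Omega'$. Boundary estimates for the Poisson equation then bound $|\nabla u_\lambda|$ in a smaller neighborhood of $\partial\Omega$. Hence the uniform bounds hold in all of $\Omega$.

As $\lambda\uparrow\lambda^\star$, the functions $u_\lambda$ converge to $u^\star$ weakly in $H^1_{\rm loc}(\Omega)$. For $q>1$, the $L^{q,\infty}$ quasinorm of a function $\psi$ is equivalent to $\sup_A|A|^{1/q-1}\int_A|\psi|$. This quantity and the $L^4$ norm are lower semicontinuous under weak convergence, so the bounds pass to $u^\star$.
\end{proof}

\end{document}
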